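\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sp}{\mathcal Sp}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\br}{\mathfrak{br}}
\newcommand{\gl}{\mathfrak{gl}_1}
\newcommand{\GL}{\mathrm{GL}_1}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\bE}{\overline E}
\newcommand{\bKO}{\overline{KO}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
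\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\ev}{ev}

\title{The Brauer group of $K(1)$-local spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We determine the full Brauer group of the $K(1)$-local category. It is cyclic of order $2p-2$ at odd primes, and is $\Z/8\oplus\Z/8\oplus\Z/2$ at the prime two. The last summand is exotic: no Galois extension of the sphere splits it. To find it, we use Rezk's logarithm to compute the $K(1)$-local Brauer group of $2$-adic K-theory over $\overline{\F}_2$. We also show, at every height, that cohomological Brauer classes relative to Morava E-theory are represented by Azumaya algebras.
\end{abstract}

\tableofcontents

\section{Introduction}

The Brauer group of a commutative ring spectrum classifies its Azumaya algebras up to Morita equivalence \cite{BRS,GL}. The definition makes sense in the $K(h)$-local category, where it gives a group $\Br_h=\Br(\Sp_{K(h)})$, one categorical level above the $K(h)$-local Picard group. Basechange to Morava E-theory gives an exact sequence
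\[ 0\to \Br_h^0\to \Br_h\to \Br(E_h)^{\mathbb G_h}, \]
and both ends have been studied. Hopkins and Lurie \cite{HL} described $\Br(E_h)$ up to extensions when $p$ is odd. Mor \cite{Mor1,Mor2} bounded the relative group $\Br_h^0$ by a descent spectral sequence, and proved that $\Br_1^0$ is $\Z/(p-1)$ at odd primes and $\Z/8\oplus\Z/4$ at the prime two. This leaves open the image of the right-hand map, and at $p=2$ also its target. To our knowledge $\Br_h$ has not been computed for any $h\geq1$.

Our main theorem is this computation at height one. Write $\bE_h$ for Morava E-theory over $\overline{\F}_p$, the maximal Galois extension of $\Sph_{K(h)}$ \cite[\S10]{Mathew}.

\begin{introthm}[Theorems \ref{thm:odd} and \ref{thm:two}]\label{A}
There are isomorphisms
\[ \Br_1\cong\begin{cases}\Z/(2p-2)& p\text{ odd},\\ \Z/8\oplus\Z/8\oplus\Z/2& p=2.\end{cases} \]
At odd primes every class is split by $\bE_1$. At the prime two, the classes split by $\bE_1$ form the subgroup $\Z/8\oplus\Z/8$.
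\end{introthm}

So at $p=2$ there is an Azumaya algebra over the $K(1)$-local sphere that remains nontrivial over every Galois extension, and which no Picard spectral sequence detects. It comes from the torsion in the following group.

\begin{introthm}[Theorem \ref{thm:KU}]\label{B}
At the prime two, the logarithm gives an exact sequence
\[ 0\to\Z/8\to\Br(\bE_1)\xrightarrow{\ \lambda\ }\pi_{-2}\bE_1\to0. \]
The kernel is generated by an algebra structure on $\bE_1/2$.
\end{introthm}

Two parts of the argument work at all heights. The first answers a question raised in \cite[\S3]{Mor2}. Here $\Br'(\Sp_{K(h)}\mid R)$ is the group of invertible $\Sp_{K(h)}$-linear $\infty$-categories that become trivial over $R$.

\begin{introthm}[Theorems \ref{thm:BrBr} and \ref{thm:split}]\label{C}
For all $p$ and $h\geq1$, we have $\Br_h^0=\Br'(\Sp_{K(h)}\mid E_h)$. If $p$ is odd, then moreover $\Br_h=\Br'(\Sp_{K(h)}\mid\bE_h)$.
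\end{introthm}

At odd primes the whole of $\Br_h$ is therefore given by the $(-1)$-stem of the Picard spectral sequence for $\bE_h$. We do not evaluate this stem for $h\geq2$, and we do not determine the image of $\Br_h\to\Br(\bE_h)$ when $p=2$ and $h\geq2$.

Most of our work is at the prime two. There $KU_2/2$ is Azumaya, as Baker and Lazarev discovered \cite{BL}. Its algebra structures were studied by Angeltveit \cite{Ang}, and they arise as Thom spectra over the circle \cite{Basu,HL}. We attach a power series to each such Thom spectrum, and show that the logarithm of its Brauer class is determined by the critical value of that series. Theorem \ref{B} follows by counting the algebras with critical value zero. Only the element of order two in $\Z/8$ is Galois invariant, and it remains to show that it descends to the sphere. We do this by obstruction theory on the moduli space of a small algebra representing it. The essential obstruction vanishes because of a Toda bracket that is nonzero in this algebra.

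\subsection{Outline of the paper}
Section \ref{sec:gen} proves the first half of Theorem \ref{C}. In Section \ref{sec:thom} we construct Azumaya algebras as Thom spectra and compute their logarithms, and in Section \ref{sec:KU} we deduce Theorem \ref{B}. Section \ref{sec:main} completes the proofs of Theorems \ref{A} and \ref{C}.

\subsection{Notation and conventions}
\begin{itemize}
\item All modules, tensor products and Brauer groups are $K(h)$-local. An algebra $A$ is Azumaya if it is dualisable and faithful and $A\otimes A\op\simeq\End(A)$; equivalently, $\Mod_A$ is invertible \cite[\S2]{HL}. The Brauer spectrum $\br(R)$ has $\pi_0=\Br(R)$, $\pi_1=\Pic(R)$ and $\tau_{\geq2}\br(R)=\Sigma^2\gl R$. We write $\Br(R\mid R')$ for the kernel of basechange.
\item We put $k=\overline{\F}_p$ and $W=W(k)$, with Frobenius $\varphi$. A bar denotes basechange to the spherical Witt vectors of $k$. At height one, $\Sph=\Sph_{K(1)}$ and $E=KU_p$, with Bott class $u$ and Adams operations $\psi^a$. At $p=2$ we write $KO$ for $KO_2$.
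\item At height one we use \emph{Lang's theorem} in the following form. If $R$ is $\Sph$ or $E$, and $N$ is a dualisable $\overline R$-module with a $\varphi$-semilinear automorphism, then $\overline R\otimes_RN^{h\Z}\simeq N$. This follows from the classical theorem, as the groups $\pi_n(N/p)$ have finite length over $W$.
\item Fixed points are homotopy fixed points, and HFPSS stands for homotopy fixed point spectral sequence.
\end{itemize}
We use the following results of Mor \cite[\S\S3, 5]{Mor2}.
\begin{enumerate}
\item[(M1)] The group $\Br_1^0$ has order $p-1$ if $p$ is odd, and order $32$ if $p=2$.
\item[(M2)] At $p=2$ we have $\Br(KO\mid E)\cong\Z/4$, with trivial action of $\psi^5$. In the $C_2$-HFPSS a generator is detected in $H^2(C_2,\Z_2^\times)$, and its double in $H^6(C_2,\pi_4E)$.
\item[(M3)] At $p=2$, comparing a trivialisation with its Galois conjugates gives an isomorphism $\Br'(\Sp_{K(1)}\mid\bKO)\cong\Hom(\Z_2\times\widehat\Z,\Z/8)$, where $\Z/8=\Pic(\bKO)$ is generated by $\Sigma\bKO$.
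\item[(M4)] Call an object $N$ of an $\Sp_{K(h)}$-linear $\infty$-category $\cD$ an \emph{enriched compact generator} if $\Hom(N,-)\colon\cD\to\Sp_{K(h)}$ is conservative and preserves colimits. In that case $\cD\simeq\Mod_{\End(N)}$. If $R$ is a finite Galois extension of the sphere and $\Mod_R(\cD)$ has an enriched compact generator, then so does $\cD$.
\end{enumerate}

\section{Descent for compact generators}\label{sec:gen}

Mor's descent theorem (M4) requires a dualisable extension, which $E_h$ is not. We get around this by descending a generator to a finite level.

\begin{thm}\label{thm:BrBr}
Let $R$ be a Galois extension of $\Sph_{K(h)}$ of the form $\bE_h^{hH}$, with $H$ a closed normal subgroup of the Galois group. Then every class in $\Br'(\Sp_{K(h)}\mid R)$ is represented by an Azumaya algebra.
\end{thm}

\begin{proof}
Let $\cD$ represent the class, and write $R=\varinjlim R_i$ with each $R_i$ finite Galois. Since $\cD$ is dualisable over the compactly generated $\infty$-category $\Sp_{K(h)}$, it is dualisable over spectra. The same holds for each $\Mod_{R_i}(\cD)$. The colimit of these in $\Pr^L$ is $\Mod_R(\cD)$, and the transition functors have colimit-preserving right adjoints. Passage to compact objects commutes with such filtered colimits, by a theorem of Efimov \cite[Proposition 2.70]{Efimov}; see also \cite[Proposition 2.50]{Ramzi}.

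Let $L$ be a finite complex of type $h$. The compact generator $R\otimes L$ of $\Mod_R\simeq\Mod_R(\cD)$ is therefore the basechange of a compact object $N\in\Mod_{R_i}(\cD)$. The functor $\Hom(N,-)$ preserves $K(h)$-local colimits, as one checks after tensoring with $L$. It is linear because $\Sp_{K(h)}$ is generated by dualisable objects. So if $\Hom(N,Z)=0$, then $\Hom_R(R\otimes_{R_i}N,R\otimes_{R_i}Z)=0$. This gives $R\otimes_{R_i}Z=0$, and $Z=0$ by faithfulness. Thus $N$ is an enriched compact generator. By (M4), $\cD$ is the category of modules over an algebra, which is Azumaya since $\cD$ is invertible.
\end{proof}

\section{Explicit generators}\label{sec:thom}

\subsection{Thom spectra}\label{sec:atomic}
Call a $K(1)$-local commutative $KU_2$-algebra $R$ \emph{flat} if $\pi_1R=0$ and $R_0=\pi_0R$ is torsion-free. In this subsection $(R,I)$ is either a flat algebra with $I=(2)$, or $\bE_h$ with its maximal ideal. Let $v_1,\dots,v_r$ be a regular sequence generating $I$. An $R$-algebra $K$ is \emph{atomic} if the unit induces an isomorphism $\pi_*R/I\cong\pi_*K$. Modules over an atomic $\bE_h$-algebra are free, so Morita equivalent atomic $\bE_h$-algebras are equivalent.

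Let $T$ be a torus. A pointed map $F\colon BT\to B^2\GL R$ is a local system of invertible $R$-linear $\infty$-categories. Its colimit is $\Mod_{A_F}$, where $A_F$ is the Thom spectrum of $\Omega F$. The dual of this colimit is the colimit of $-F$, so $[A_{-F}]=-[A_F]$ when $A_F$ is Azumaya.

For an atomic algebra $K$, let $Y_K$ be the space of pairs consisting of a point of $B^2\GL R$ and a functor from it to $\Mod_K$, the pair being equivalent to $K\otimes-\colon\Mod_R\to\Mod_K$. There is a fibre sequence
\[ B\GL K\to Y_K\to B^2\GL R, \]
and pointed lifts of $F$ to $Y_K$ are the same as algebra maps $A_F\to K$; compare \cite{AB}. The homotopy of $Y_K$ is even, with $\pi_2Y_K=1+I$ and $\pi_{2n}Y_K=I\pi_{2n-2}R$ for $n\geq2$. The first part of the next lemma is due to Hopkins and Lurie \cite[\S3]{HL}.

\begin{lem}\label{lem:thom}
\begin{enumerate}
\item[(i)] Every atomic algebra is of the form $A_F$, where $F$ sends a basis of $\pi_2BT$ to the units $1-v_i$.
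\item[(ii)] Over $KU_2$ or $\bE_h$, the central element $\psi^{-1}$ of the stabiliser group satisfies $(\psi^{-1})^*A_F\simeq A_{-F}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $BT$ has even cells, the classes $1-v_i$ extend to a map $BT\to Y_K$. The resulting map $A_F\to K$ is an equivalence, because $A_F$ is the Koszul complex on the $v_i$.

(ii) The Atiyah--Hirzebruch spectral sequence shows that $F$ is determined by its effect on $\pi_2$ and its rational classes in $H^{2n}(BT,\pi_{2n-2}R\otimes\mathbb Q)$, $n\geq2$. The operation $\psi^{-1}$ acts on $\pi_{2n-2}R$ by $(-1)^{n-1}$, and inversion of $T$ acts on $H^{2n}$ by $(-1)^n$. Their composite sends $F$ to $-F$.
\end{proof}

\subsection{Potentials}
From now until Section \ref{sec:main}, $p=2$, $h=1$ and $R$ is flat. Let $\cG(R)$ be the set of pointed homotopy classes $F\colon\CP^\infty\to B^2\GL R$ that restrict to $-1$ on $S^2$. Then $A_F=R/2$ as a module. For $n\geq2$, let $\cG_n(R)$ be the group of classes that are trivial on $\CP^{n-1}$. These groups form a complete filtration with $\cG_n/\cG_{n+1}\cong\pi_{2n-2}R\cong R_0$, and $\cG(R)$ is a torsor under $\cG_2(R)$. We call the image of $H\in\cG_n$ in $R_0$ its \emph{leading coefficient}, and call it \emph{odd} if it is nonzero modulo $2$.

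\begin{lem}\label{lem:compare}
Let $F\in\cG(R)$ and $K=A_F$, and let $H\in\cG_n(R)$ have leading coefficient $c$.
\begin{enumerate}
\item[(i)] If $c$ is odd, then $F+H$ does not lift to $Y_K$ on $\CP^n$. In particular $A_{F+H}\not\simeq K$.
\item[(ii)] If $c$ is even, there is $F'\in\cG(R)$ that agrees with $F+H$ on $\CP^n$ and has $A_{F'}\simeq K$.
\end{enumerate}
Consequently, two inequivalent algebras given by maps that agree on $\CP^m$ can be written as $A_F$ and $A_{F+H}$, with $H\in\cG_n$, $n>m$, and odd leading coefficient.
\end{lem}

\begin{proof}
Pointed lifts on $\CP^{n-1}$ are unique up to homotopy, since $B\GL K$ has homotopy in odd degrees. The obstruction to lifting $F+H$ on the $2n$-cell is $c\bmod2\in\pi_{2n-2}K$. Any map $\CP^n\to Y_K$ extends to $\CP^\infty$. This proves (i) and (ii). For the last claim, take the first $n$ at which one map fails to lift to the space $Y_K$ of the other algebra.
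\end{proof}

Write $R^0(\CP^\infty)=R_0[[t]]$ and $x=\log(1+t)$. The rationalisation of $F$ is a series
\[ f=\sum_{n\geq2}c_nx^n,\qquad c_n\in R_0[1/2], \]
where we omit a factor $u^{-1}$. We call $f$ the \emph{potential} of $F$. It is additive in $F$ and determines $F$.

The ring $R_0$ has a natural Frobenius lift $\varphi(a)=a^2+2\delta(a)$. The Bousfield--Kuhn functor identifies $L_{K(1)}\gl R$ with $R$, so localisation gives a natural map of spectra
\[ \lambda\colon\br(R)\to L_{K(1)}\br(R)\simeq\Sigma^2R. \]
By Rezk's formula \cite{Rezk}, $\lambda$ acts on $\pi_{2n}=R_0u^{n-1}$ as $1-2^{n-2}\varphi$ for $n\geq2$. Applying $\lambda$ to $F$ shows that
\begin{equation}\label{eq:g}
g:=\sum_{n\geq2}\bigl(c_n-2^{n-2}\varphi(c_n)\bigr)x^n=\sum_{n\geq2}g_nt^n\quad\text{has all }g_n\in R_0.
\end{equation}
The assignment $H\mapsto g$ is an isomorphism $\cG_n\cong t^nR_0[[t]]$ for $n\geq3$, as it is so on associated graded groups. Over $W$, condition \eqref{eq:g} is a form of the integrality condition for the ``$2$-functions'' of \cite{SVW}.

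Pull $F$ back along the multiplication $S^2\times\CP^\infty\to\CP^\infty$ and subtract its pullback along the projection. This gives a unit $y\in R_0[[t]]^\times$, with
\[ y(0)=-1,\qquad\log(-y)=df/dx. \]
Hence the coefficient of $t^n$ in $f$ has denominator at most $n^2$, and $f$ converges for $t\in2R_0$.

\begin{prop}\label{prop:crit}
For $F\in\cG(R)$, the algebra $A_F$ is Azumaya and $c_2\in\frac12+R_0$. There is a unique $t_0\in2R_0$ with $y(t_0)=1$, and $t_0\equiv2\pmod4$. The map
\[ \ev\colon\pi_*R^{\CP^\infty}\to\pi_*\End(\mathrm{id}_{\Mod_{A_F}})=\pi_*R \]
induced by taking colimits is evaluation at $t_0$.
\end{prop}

\begin{proof}
The first claim is proved as in \cite{BL}. Let $\beta$ be the Bockstein of $A=R/2$. Unital multiplications on $A$ differ by multiples of $\beta\otimes\beta$, so they all have the same commutator. For $KU/2$ this is classically $u\,\beta\otimes\beta$; see \cite{Strickland}. The left $A$-module $A\otimes A\op$ is free on $1$ and on the class given by the difference of the two maps $A\to A\otimes A\op$. These map to the basis $1,u\beta$ of $\End(A)$, so $A$ is Azumaya.

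The map $\ev$ is a homomorphism of $\pi_*R$-algebras. On units it is the effect on $\pi_2$ of the map that sends a local system on $\CP^\infty$ to its colimit. The translates of $F$ form a family parametrised by $\CP^\infty$, whose class in $\pi_2$ is $y$. Colimits are invariant under translation, so $\ev(y)=1$.

Write $y=-1+y_1t+\cdots$, so that $y_1=-2c_2$. Over $KU_2$ we have $\ev(t)\in2\Z_2$, since $1+t$ is a unit, and $\ev(y)=1$ then forces $y_1$ to be odd. As $\cG(R)$ is a $\cG_2(R)$-torsor, we get $c_2\in\frac12+R_0$ for every $R$. Weierstrass preparation now gives $R_0[[t]]/(y-1)\cong R_0$, with $t\mapsto t_0\equiv2\pmod4$.
\end{proof}

The derivative of $f$ vanishes at $t_0$, and we call $V(F)=f(t_0)\in R_0[1/2]$ the \emph{critical value} of $F$. It is natural in $R$, and $V(-F)=-V(F)$.

\subsection{The logarithm}
We will use the free $K(1)$-local commutative $\bE$-algebra $\bE\{a\}$ on a class of degree zero. By McClure's theorem \cite[Chapter IX]{BMMS} it is flat, with
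\[ \pi_0\bE\{a\}=W[a_0,a_1,\dots]^\wedge_2,\qquad a_i=\delta^i(a). \]
The maps $a\mapsto0$ and $a\mapsto1$ give a surjection $\pi_*\bE\{a\}\to\pi_*\bE\times\pi_*\bE$. By induction over skeleta, any two elements of $\cG(\bE)$ are the specialisations of a single element of $\cG(\bE\{a\})$.

\begin{thm}\label{thm:log}
For $F\in\cG(\bE)$ we have $\lambda[A_F]=\bigl(V(F)-\frac14\varphi V(F)\bigr)u^{-1}$.
\end{thm}

\begin{proof}
For any flat $R$ and $F\in\cG(R)$, let $\Delta(F)\in R_0[1/2]$ be the difference of the coefficients of $u^{-1}$ on the two sides. We first show that $\Delta$ is constant to first order.

We have $\pi_0R^{S^4}=R_0[\varepsilon]/\varepsilon^2$, with $\varphi(\varepsilon)=4\varepsilon$. Let $F'\in\cG(R^{S^4})$ restrict to $F$ at the basepoint. Then $F'-F$ is an element of $\pi_4\Map_*(\CP^\infty,B^2\GL R)$. It has the form $u\xi(t)$ with $\xi\in R_0[[t]]$, and the potential of $F'$ is $f+\varepsilon\xi$. Since $t_0$ is a critical point of $f$, we get $V(F')=V(F)+\varepsilon\xi(t_0)$. On the other hand, $A_{F'}$ defines a family $S^4\to\Omega^\infty\br(R)$. By Proposition \ref{prop:crit} its class in $\pi_4\br(R)$ is $u\xi(t_0)$. So both sides of the formula change by $\varepsilon(1-\varphi)\xi(t_0)$, and $\Delta(F')=\Delta(F)$.

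Now take $R=\bE\{a\}$. For $b\in W$, the map $R\to R^{S^4}$ with $a\mapsto a+b\varepsilon$ defines a continuous $W$-linear derivation $D_b$ of $R_0$. We have just shown that $D_b\Delta(F)=0$. Compatibility with $\delta$ gives $D_b(\delta z)=2\varphi(D_bz)-zD_bz$, so $D_ba_i$ has constant term $2^i\varphi^i(b)$.

Suppose that $\Delta(F)$ is nonconstant, and let $P$ be its nonzero homogeneous part of least positive degree in the $a_i$. Then
\[ \sum_i2^i\varphi^i(b)\,\partial P/\partial a_i=0\qquad\text{for all }b\in W. \]
But a relation $\sum e_i\varphi^i(b)=0$ for all $b$, with $e_i\to0$, forces every $e_i$ to vanish: otherwise, after scaling and reducing modulo $2$, it gives a nonzero polynomial vanishing on $k$. So all $\partial P/\partial a_i$ vanish, a contradiction.

Thus $\Delta(F)$ is a constant, and $\Delta$ takes a single value on $\cG(\bE)$. That value is zero, since $\Delta(-F)=-\Delta(F)$.
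\end{proof}

For $m\in\Z_2^\times$ there is a class $F_m\in\cG(E)$ with potential $mx^2/2$. To construct it, first arrange $c_2=m/2$, and then add an element of $\cG_3$ to make $g=0$. Put $A_m=A_{F_m}$. Here $t_0=-2$ and $V=0$, so $\lambda[A_m]=0$.

\section{Completed K-theory}\label{sec:KU}

In this section we work over $\bE$, and put $\alpha=[A_1]\in\Br(\bE)$.

\begin{lem}\label{lem:dichotomy}
If $B$ is an Azumaya $\bE$-algebra, then $[B]$ or $[B]+\alpha$ is represented by an atomic algebra.
\end{lem}

\begin{proof}
Put $K=A_1$ and $\Lambda=\pi_*(K\otimes B)$. This is a finite-dimensional graded algebra over $K_*=k[u^{\pm1}]$, on which the Bockstein acts as a derivation $Q$ with $Q^2=0$.

Since $B$ is Azumaya, $\pi_*(K\otimes B\otimes B\op)=\End_{K_*}(\Lambda)$. By the K\"unneth formula this ring is generated by $\pi_*(K\otimes B)$ and $\pi_*(K\otimes B\op)$. The former acts by left multiplications. The latter acts through $\pi_*(\End(K)\otimes B\op)$, and $\End(K)$ is free over $K\op$ on $1$ and $\beta$. So $\End_{K_*}(\Lambda)$ is generated by left multiplications, right multiplications and $Q$. It follows that $\Lambda$ has no proper nonzero $Q$-stable graded ideal, and that central elements killed by $Q$ lie in $K_*$.

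We now argue as in the theory of differentiably simple rings \cite{Block}. Note first that a simple graded algebra with centre $K_*$ is a graded matrix algebra, because $k$ is algebraically closed and $K_*[\sqrt u]$ is commutative.

Suppose that $Q$ is nonzero on the centre of $\Lambda$. Then there is a central $z$ with $Qz=1$, and $\Lambda=S\oplus zS$ for $S=\ker Q$. An ideal $J$ of $S$ gives a $Q$-stable ideal $J+zJ$, so $S$ is simple, and its centre is $K_*$. Since $Q$ is acyclic, the module $B$ is a sum of shifts of $\bE/2$, and $\pi_*B=S$. A primitive idempotent $e\in\pi_0B$ gives an atomic algebra $eBe$ that is Morita equivalent to $B$.

Otherwise the centre of $\Lambda$ is $K_*$. Let $J$ be the graded radical. The ideal $J\cap Q^{-1}J$ is $Q$-stable, so it vanishes, and $Q\colon J\to\Lambda/J$ is an injective map of bimodules. If $J\neq0$, this map is also surjective, because $J+QJ$ is a $Q$-stable ideal. The preimage of $1$ is then a central element not killed by $Q$, which is impossible. So $\Lambda$ is semisimple, and hence a matrix algebra. A primitive idempotent now gives an atomic algebra Morita equivalent to $K\otimes B$.
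\end{proof}

Next we estimate the critical value, using the coefficients $g_n$ of \eqref{eq:g}. Note that $g_2=c_2-\varphi(c_2)$.

\begin{lem}\label{lem:estimate}
Let $F\in\cG(\bE)$.
\begin{enumerate}
\item[(i)] We have $V(F)\equiv4g_2+8g_3+8(g_2+g_3)^2\pmod{16}$.
\item[(ii)] If $n\geq4$ and $H\in\cG_n$ has leading coefficient $c$, then $V(F+H)\equiv V(F)+2^nc\pmod{2^{n+1}}$.
\end{enumerate}
\end{lem}

\begin{proof}
Parametrise the disc $2+4W$ by $t=-1-e^{4s}$ with $s\in W$. Thus $t=-2(1+2s+4s^2)$ modulo $32s^3$. Equation \eqref{eq:g} says that $f(t)=g(t)+\frac14f^\varphi\bigl((1+t)^2-1\bigr)$, where $f^\varphi$ has conjugated coefficients. On this disc $f$ is therefore the restricted power series
\[ \Phi(s)=g(t)+16\varphi(c_2)s^2+\sum_{j\geq3}2^{3j-2}\varphi(c_j)s^j. \]
By \eqref{eq:g} we have $j!\,c_j\in W$, so the $j$th term of the sum is divisible by $2^{2j-1}$. Expanding gives
\[ \Phi(s)\equiv\Phi(0)+16(g_2+g_3)s+8(1+2d)s^2\pmod{32} \]
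for some $d\in W$, and $\Phi(0)\equiv4g_2+8g_3\pmod{16}$. By Hensel's lemma $\Phi'/16$ has a unique root $s_0$, and $s_0\equiv g_2+g_3\pmod2$. This proves (i).

Adding $H$ changes $g$ by an element of $t^nW[[t]]$ with leading coefficient $c$ modulo $2$, and it leaves $c_j$ unchanged for $j<n$. So $\Phi$ changes by $2^nc$ modulo $2^{n+1}$, and $s_0$ moves by a multiple of $2^{n-3}$. The Taylor coefficients of $\Phi$ at $s_0$ of order at least two lie in $8W$. Moving $s_0$ therefore contributes a multiple of $2^{2n-3}$, and $2n-3\geq n+1$.
\end{proof}

\begin{lem}\label{lem:five}
The map $F_{-3}$ lifts to $Y_{A_1}$ on $\CP^2$ but not on $\CP^3$. This holds over both $E$ and $\bE$.
\end{lem}

\begin{proof}
The difference $F_{-3}-F_1$ has leading coefficient $-2$, which gives the lift on $\CP^2$. For the second claim it suffices to work over $\bE$.

Suppose that $F\in\cG(\bE)$ lifts to $Y_{A_1}$. By Lemma \ref{lem:compare}, $c_2=\frac12+2b$ for some $b\in W$. Put $r(F)=b+g_3\in k$. Since $A_F\simeq A_1$, Theorem \ref{thm:log} gives $V(F)=0$, and Lemma \ref{lem:estimate}(i) becomes $r(F)+r(F)^2=0$.

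We claim that $r(F)=0$. Let $R=\bE\{a\}$. The map $Y_{R\otimes A_1}\to Y_{A_1}\times Y_{A_1}$ given by $a\mapsto0,1$ is surjective on homotopy groups, so its fibre has even homotopy. Hence $F$ and $F_1$ are specialisations of some $\widetilde F\in\cG(R)$ that lifts to $Y_{R\otimes A_1}$. The same formula defines a polynomial $r(\widetilde F)\in k[a_0,a_1,\dots]$. Every $k$-point of this ring comes from a map $R\to\bE$, since $w\mapsto(\delta^iw\bmod2)_i$ is a bijection $W\to k^{\mathbb N}$. So $r(\widetilde F)$ takes its values in $\F_2$, and is constant. Thus $r(F)=r(F_1)=0$.

A lift of $F_{-3}$ on $\CP^3$ would extend to a lift of some $F$ with the same $c_2$ and $c_3$. This $F$ has $b=-1$ and $g_3=0$, so $r(F)=1$, a contradiction.
\end{proof}

\begin{lem}\label{lem:three}
We have $3\alpha=[A_3]$.
\end{lem}

\begin{proof}
The algebra $A_1^{\otimes3}$ is the Thom spectrum on a three-torus with potential $(x_1^2+x_2^2+x_3^2)/2$. The lattice $\Z^3$ contains, with index three, the orthogonal sum of $\Z(1,1,1)$ and $L=\{\sum x_i=0\}$. Pullback along the corresponding isogeny does not change the $2$-complete Thom spectrum. As in Lemma \ref{lem:thom}(ii), the pulled back map is determined by its potential and its effect on $\pi_2$. It is therefore the sum of $F_3$ and a map $F'$ on the torus of $L$ that is trivial on $\pi_2$.

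So $A_1^{\otimes3}\simeq A_3\otimes A_{F'}$, and $A_{F'}$ is Azumaya. Its homotopy is free over $\pi_*\bE$, since $\Omega F'$ is null. Thus $Q=0$ in the proof of Lemma \ref{lem:dichotomy}, and $\pi_*A_{F'}/2$ is a matrix algebra. A primitive idempotent lifts to $e\in\pi_0A_{F'}$, and $eA_{F'}e\simeq\bE$. Hence $A_{F'}$ is Morita trivial.
\end{proof}

\begin{thm}\label{thm:KU}
The map $\lambda\colon\Br(\bE)\to\pi_{-2}\bE$ is surjective, with kernel $\Z/8\{\alpha\}$. The subgroup of $\Br(\bE)$ fixed by $\psi^{-1}$ is $\{0,4\alpha\}$.
\end{thm}

\begin{proof}
Choose $c_2$ and then add suitable elements of $\cG_3,\cG_4,\dots$ in turn. By Lemma \ref{lem:estimate} and the surjectivity of $z\mapsto z+z^2$ on $k$, this realises every element of $4W$ as a critical value. The map $1-\varphi/4\colon4W\to W$ is bijective, so $\lambda$ is surjective.

We next count atomic algebras in the kernel, that is, those with $V=0$. Write $c_2=\frac12+b$. Lemma \ref{lem:estimate}(i) forces $b\bmod2\in\F_2$. By Lemma \ref{lem:compare}, algebras with the same value of $b\bmod2$ can be represented by maps that agree on $\CP^2$. For such maps, Lemma \ref{lem:estimate}(i) leaves two possibilities for $g_3\bmod2$. If these also agree, the maps can be chosen to agree on $\CP^3$. The algebras are then equivalent, by the last part of Lemma \ref{lem:compare} and Lemma \ref{lem:estimate}(ii). So the kernel contains at most four atomic classes, and has order at most eight by Lemma \ref{lem:dichotomy}.

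By Lemma \ref{lem:three}, $4\alpha=[A_1]-[A_{-3}]$, and this is nonzero by Lemma \ref{lem:five}. So $\alpha$ has order eight. Finally, $\psi^{-1}$ acts by $-1$ on $\pi_{-2}\bE$ and on $\alpha$, which gives the fixed subgroup.
\end{proof}

\section{Computing $\Br_1$}\label{sec:main}

We begin with a remark valid at height one for every prime. Let $B$ and $B'$ be Azumaya $E$-algebras, and let $P$ be an invertible bimodule between $\overline B$ and $\overline{B'}$. Since $\Pic(\bE)=\Z/2$, we have $\varphi^*P\simeq P$ or $\varphi^*P\simeq\Sigma P$. In the first case $P$ descends to $E$ by Lang's theorem. In particular $|\Br(E\mid\bE)|\leq2$, and so
\begin{equation}\label{eq:bound}
|\Br(\Sph\mid\bE)|\leq2\,|\Br_1^0|.
\end{equation}

\subsection{Odd primes}
We use the following consequence of the main theorem of \cite{HL}. For $p$ odd, $\Br(\bE_h)$ is the product of the Brauer--Wall group $\mathrm{BW}(k)=\Z/2$ and an inverse limit of groups killed by powers of $p$.

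\begin{thm}\label{thm:split}
If $p$ is odd, then $\Br_h\to\Br(\bE_h)$ is zero for every $h\geq1$.
\end{thm}

\begin{proof}
Let $K$ be the residue field of $\bE_h$ with its unique homotopy commutative product. Its Bocksteins $Q_1,\dots,Q_h$ are derivations, and they generate the exterior algebra $\pi_*\End_{\bE_h}(K)$ over $K_*$ \cite{Strickland}. For an Azumaya $\bE_h$-algebra $B$, the ring $\Lambda_B=\pi_*(K\otimes B)$ is a central simple superalgebra over $K_*$. Its dimension is either $n^2$ or $2n^2$, and in the second case its ungraded centre is generated by an odd unit. This distinction defines a homomorphism $\Br(\bE_h)\to\Z/2$. It is nonzero on the Azumaya algebra $\bE_h[\sqrt u]$ of \cite{GL}, and so it is nonzero on the unique element of order two.

Now let $B=\bE_h\otimes A$, with $A$ Azumaya over $\Sph_{K(h)}$. The superalgebra $K(h)_*A$ is central simple over $K(h)_*$, which is concentrated in degrees divisible by four. An odd unit in its ungraded centre would square to a nonzero scalar of degree $2\bmod4$. Hence $\dim\Lambda_B=\dim K(h)_*A$ is a square. It remains to show that $2[B]=0$.

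For any Azumaya algebra $C$ over $\bE_h$, the derivation $Q_i$ of $\Lambda_C$ is $[y_i,-]$ for a unique element $y_i$ of degree $-1$. The supercommutators $[y_i,y_j]\in K_{-2}$ form a symmetric matrix $c(C)$, which is additive under tensor products. Since $\psi^{-1}$ fixes $B$ and the $Q_i$ but negates $K_{-2}$, we have $c(B)=0$.

Choose an atomic Azumaya algebra $K_1$; these exist by \cite{Ang,HL}. The matrix $c(K_1)$ is nondegenerate. Indeed, a nonzero vector in its radical would give a nonzero odd element of $\bigcap\ker Q_i=\pi_*K_1$. Put $C=B\otimes K_1$. The $y_i$ generate a nondegenerate Clifford algebra in $\Lambda_C$. So $\Lambda_C$ is the tensor product of this Clifford algebra with its supercommutant $S=\bigcap\ker Q_i$, and is free over the exterior algebra on the $Q_i$. A basis of the dual module gives an equivalence from $C$ to a sum of shifts of $K$, and so $\pi_*C=S$. The superalgebra $S$ is central simple of dimension $\dim\Lambda_B$, so it is a matrix algebra. Thus $C$ is Morita equivalent to an atomic algebra $K_2$.

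We conclude that $[B]=[K_2]-[K_1]$. By Lemma \ref{lem:thom}, $\psi^{-1}$ negates this class. It also fixes it, so $2[B]=0$.
\end{proof}

Together with Theorem \ref{thm:BrBr}, this proves Theorem \ref{C}.

\begin{thm}\label{thm:odd}
If $p$ is odd, then $\Br_1\cong\Z/(2p-2)$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:split}, \eqref{eq:bound} and (M1), we have $|\Br_1|\leq2p-2$. If $\overline A\simeq\End(P)$ over $\overline{\Sph}$, then $\varphi^*P\simeq L\otimes P$ for an invertible module $L$. The degree of $K(1)_*L$ does not depend on $P$, and defines a homomorphism $\Br(\Sph\mid\overline{\Sph})\to\Z/(2p-2)$. It suffices to show that this is surjective.

Let $P=\bigoplus_{i=0}^{2p-3}\Sigma^i\Sph/p$. The Adams self-map gives an equivalence $\Sigma P\simeq P$, and hence an automorphism $\theta$ of the algebra $\End(P)$. Let $A$ be the fixed points of $\varphi\otimes\theta$ on $\overline{\Sph}\otimes\End(P)$. By Lang's theorem $\overline A\simeq\End(\overline P)$, so $A$ is Azumaya. Its invariant is $\pm1$.
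\end{proof}

\subsection{The case $p=2$}
By (M3) and Theorem \ref{thm:BrBr}, $\Br(\Sph\mid\bKO)$ has order $64$. So \eqref{eq:bound} and (M1) give
\[ \Br(\Sph\mid\bE)=\Br(\Sph\mid\bKO)\cong\Z/8\oplus\Z/8. \]
Theorem \ref{thm:KU} now yields an exact sequence
\begin{equation}\label{eq:main}
0\to\Z/8\oplus\Z/8\to\Br_1\to\Z/2\{4\alpha\}.
\end{equation}
We will show that the last map is a split surjection.

\subsubsection{A small representative}
We work over $E=KU_2$, and let $\sigma=\psi^{-1}$ generate $C_2$. Put
\[ K=A_1,\qquad K'=A_{-3},\qquad B=(K')\op\otimes K, \]
so that $[\overline B]=4\alpha$. Right $B$-modules are $K'$-$K$-bimodules. Let $M$ be the free one of rank one, and write $B/E$ for the cofibre of the unit.

\begin{lem}\label{lem:B}
\begin{enumerate}
\item[(i)] We have $\pi_*B=\F_2[u^{\pm1}][q]/q^2$ with $|q|=1$, and $\langle q,q,q\rangle=\{u^2\}$.
\item[(ii)] Every $B$-module with $2\cdot\mathrm{id}=0$ is a sum of copies of $M$ and $\Sigma M$, and $M\not\simeq\Sigma M$. The same holds over $\bE$.
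\item[(iii)] For every $a\in\Z_2^\times$ we have $(\psi^a)^*B\simeq B\simeq B\op$.
\item[(iv)] We have $\pi_1(B/E)=\Z_2j\oplus\F_2q$ with $\partial j=2\in\pi_0E$, and every $\sigma$-semilinear automorphism of $B$ sends $j$ to $j+q$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The lift on $\CP^2$ from Lemma \ref{lem:five} gives an algebra map from the Thom spectrum on $\Omega\CP^2$ to $K$. The fibre $\Omega S^5$ of $\Omega\CP^2\to S^1$ is $3$-connected, so a section of this map is an H-map over $S^1$. Hence $K'\cong K$ as algebras in the homotopy category of $E$-modules. So $B\cong\End(E/2)$ in the same sense, which gives $\pi_*B$.

Bimodules are local systems of $K$-modules on $\CP^\infty$, twisted by $F_{-3}$. The lift on $\CP^2$ is such a local system $\mathcal L$ of rank one on $\CP^2$. Let $N$ be its left Kan extension to $\CP^\infty$. The underlying $K$-module of $N$ is the colimit of $\mathcal L$ over the homotopy fibre $S^5$ of $\CP^2\to\CP^\infty$. This is the cofibre of the class in $\pi_4K$ that obstructs a lift on $\CP^3$. That class is a unit by Lemma \ref{lem:five}, so $N=0$.

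On the other hand, the skeleta of $\CP^2$ filter $N$ with quotients $M$, $\Sigma^2M$ and $\Sigma^4M$. So there is an exact triangle
\[ \Sigma M\to M\to\Sigma^3M\to\Sigma^2M. \]
All three maps have odd degree, and none is zero because $M$ is indecomposable. Each is therefore $q$ times a power of $u$. The Toda bracket of the three maps of an exact triangle contains the identity, so $u^2\in\langle q,q,q\rangle$. The indeterminacy is zero.

(ii) Since $K$ is Azumaya, the free $K$-bimodule $K\otimes K$ is equivalent to $K\otimes K^\vee$. Tensoring with a $K'$-$K$-bimodule $N$ shows that $N\otimes K^\vee$ is the bimodule induced from the $K'$-module $N$, which is free. If $2\cdot\mathrm{id}_N=0$, then $N$ is a retract of $N\otimes K^\vee$. So $\pi_*N$ is projective over the graded local ring $\pi_*B$, and hence free. Finally, $\pi_*B$ has no odd unit.

(iii) Let $B'$ be $(\psi^a)^*B$ or $B\op$. Then $[\overline{B'}]=4\alpha$, since this is the only element of order two in $\Br(\bE)$. By (ii) we can choose an invertible bimodule that carries the free $\overline{B'}$-module to $\overline M$. Its Frobenius conjugate has the same property, so the bimodule descends to $E$ by the remark opening this section. By (ii) again, the resulting Morita equivalence matches the free modules, so $B'\simeq B$.

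(iv) The exact sequence $0\to\pi_1B\to\pi_1(B/E)\to2\Z_2\to0$ gives the group. The two classes with boundary $2$ correspond to the two extensions of the unit to a map $E/2\to B$. Let $\mu\neq\mu\op$ be the multiplications of $K$ and $K\op$ on $E/2$. The inclusions of $K$ and $(K')\op$ are such extensions, and are multiplicative for $\mu$ and $\mu\op$ respectively. They are split injective, so neither is multiplicative for both products. Thus they are the two extensions. Since $\sigma^*K\simeq A_{-1}\simeq K\op$, a $\sigma$-semilinear automorphism exchanges them.
\end{proof}

Let $\cM$ be the space of $E$-algebras equivalent to $B$, and let $\cB$ be the component of $[B]$ in $\Omega^\infty\br(E)$. By Lemma \ref{lem:B}(iii), the group $\Z_2^\times$ acts on the map $\cM\to\cB$. The fibre of this map is the space of generators with endomorphism algebra equivalent to $B$; compare \cite[\S5]{GL}. By Lemma \ref{lem:B}(ii) the fibre consists of two copies of $B\GL B$, which are exchanged by $\pi_1\cB=\Z/2$. Hence $\cM$ is simply connected with even homotopy, and the groups $P_n=\pi_{2n}\cM$ fit in exact sequences
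\[ 0\to\pi_1B\to P_1\to\Z_2^\times\to0,\qquad 0\to\pi_{2n-1}B\to P_n\to2\pi_{2n-2}E\to0\quad(n\geq2). \]

\begin{lem}\label{lem:P}
\begin{enumerate}
\item[(i)] We have $H^3(C_2,P_1)=0$, and $H^2(C_2,P_1)\to H^2(C_2,\Z_2^\times)$ is injective.
\item[(ii)] For $n\geq2$ and $s>0$, the map $H^s(C_2,P_n)\to H^s(C_2,2\pi_{2n-2}E)$ is zero. Its source vanishes if $s\equiv n\pmod2$.
\item[(iii)] We have $\pi_{-1}(\tau_{\geq n}\br(E))^{hC_2}=0$ for $n=6$ and $n=8$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $P_n=\pi_{2n-1}(\GL B,\GL E)$, which translation by $1$ identifies with $\pi_{2n-1}(B/E)$. For $n\geq2$ this identification is additive. For $n=1$ the group law is $v*v'=v+(1+\partial v)v'$, as one sees by multiplying paths.

By Lemma \ref{lem:B}(iv), $P_1\cong\F_2[C_2]\oplus(1+4\Z_2)$, where the first summand is generated by $-j$ and $q$. This gives (i). For $n\geq2$, the submodule $2\Z_2ju^{n-1}\subset P_n$ maps isomorphically to $4\pi_{2n-2}E$, and the quotient is $\F_2[C_2]$. This gives (ii).

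For (iii), the $d_3$-differentials in this range agree with the additive ones \cite[\S5]{MS}, which are generated by $d_3(u^2)=\eta^3$. The classes in the relevant stem are $\eta^{2i+3}u^{-i-3}\in H^{2i+3}(C_2,\pi_{2i}E)$ for odd $i\geq3$. Such a class supports a $d_3$ if $i\equiv3\pmod4$, and is hit by one if $i\equiv1\pmod4$.
\end{proof}

\subsubsection{Descent to $KO$}

\begin{prop}\label{prop:fixed}
The $C_2$-space $\tau_{\leq6}\cM$ has a fixed point.
\end{prop}

\begin{proof}
Since $H^3(C_2,P_1)=0$, the space $\tau_{\leq2}\cM$ has a fixed point. Let $o\in H^5(C_2,P_2)$ be the obstruction to lifting it to $\tau_{\leq4}\cM$. As $H^7(C_2,P_3)=0$, it suffices to prove that $o=0$.

\emph{Step 1: reduction to the fibre.} Form the Moore--Postnikov factorisation $\cM\to\cM'\to\cB$ in which the fibre of the second map is the $3$-truncation of the fibre of $\cM\to\cB$. Then $\pi_2\cM'=P_1$ and $\pi_4\cM'=2\pi_2E$, while $\pi_n\cM'=\pi_n\cB$ for $n\geq5$. By Lemma \ref{lem:P}(ii), the class $o$ maps to zero in $H^5(C_2,\pi_4\cM')$. So our fixed point lifts to $\tau_{\leq4}\cM'$, and then to $\cM'$ by Lemma \ref{lem:P}(iii).

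Let $Y$ be the fibre of $\cM\to\cM'$ over this fixed point. It is a $C_2$-space with underlying space $\tau_{\geq4}B\GL B$. The class $o$ is the image of the primary obstruction $o'\in H^5(C_2,\pi_4Y)=\F_2$ to a fixed point of $Y$.

\emph{Step 2: reduction to a differential.} Let $\cP$ be the $6$-truncation of the fibre of $\Sigma^\infty_+Y\to S^0$. Since $Y$ is $3$-connected, Freudenthal's theorem shows that $\tau_{\leq6}Y$ is equivariantly a torsor under $\Omega^\infty\cP$. The class of this torsor in $\pi_{-1}\cP^{hC_2}$ has leading term $o'$. So $o'$ is a permanent cycle in the HFPSS of $\cP$, and it suffices to show that the generator of $H^5(C_2,\pi_4\cP)$ supports a nonzero $d_2$ or $d_3$.

Let $w$ generate $H^1(C_2,\F_2)$. The integral lift of $w^4$ is pulled back from $\mathbb{HP}^\infty$, so it is a permanent cycle in the HFPSS of $\tau_{\leq2}S^0$. The spectrum $\cP$ is a module over $\tau_{\leq2}S^0$. We may therefore divide by $w^4$ and consider the generator of $H^1(C_2,\pi_4\cP)$ instead. Its differentials can be computed over $\RP^4\subset BC_2$.

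The bundle $Y_{hC_2}\to BC_2$ has a section over $\RP^4$. This gives a local system $B_0$ of algebras on $\RP^4$ with fibre $B$, lying over the local system $E$. Since $\Omega^\infty$ is fully faithful on spectra with homotopy in degrees $[3,5]$, we have $\cP\simeq\Sigma\tau_{[3,5]}B_0$ over $\RP^4$. Consider the multiplicative spectral sequence
\[ H^*(\RP^4,\pi_*B_0)=\F_2[w,u^{\pm1},q]/(w^5,q^2). \]
It receives a map from the spectral sequence of $E$, so $\eta=wu$ is a permanent cycle and $d_3(u^2)=\eta^3$. We must show that $\eta q$ supports a nonzero $d_2$ or $d_3$.

\emph{Step 3: the differential.} First we claim that
\[ d_2(u)=w^2qu. \]
Over $\RP^1$, the class $u$ extends by means of a nullhomotopy of $(\sigma-1)u=-2u$ in $B$. The image of this extension in $B_0/E$ is a $1$-cochain with value $\pm ju$ modulo $qu$. The obstruction on the $2$-cell is therefore $(1+\sigma)(ju)=qu$, as claimed.

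If $d_2(q)\neq0$, then $d_2(\eta q)\neq0$ and we are done. So assume $d_2(q)=0$. If $d_3(q)\neq0$, then $d_3(\eta q)=w^4qu^2$. This is nonzero on the $E_3$-page, because the only possible source of a $d_2$ hitting it is the permanent cycle $\eta^2$. So it remains to rule out that $d_2(q)=d_3(q)=0$.

In that case $q$ lifts to a class $\tilde q\in\pi_1\Gamma(\RP^3,B_0)$. Its square has positive filtration. The classes of total degree two in filtrations $1$, $2$ and $3$ are $\eta q$, $\eta^2$ and $w^3qu^2=d_2(\eta u)$. Hence
\[ \tilde q^{\,2}=a\,\eta\tilde q+b\,\eta^2\qquad\text{for some }a,b\in\F_2. \]
After basechange to $\bE$, choose $r_1,r_2\in k$ with sum $a$ and product $b$, and put $q_i=\tilde q+r_i\eta$. Then $q_1q_2=q_2q_1=0$. The Toda bracket $\langle q_1,q_2,q_1\rangle\subset\pi_4\Gamma(\RP^3,\overline B_0)$ is therefore defined, and by Lemma \ref{lem:B}(i) it restricts to $u^2$ on the fibre. So $u^2$ extends over $\RP^3$. But $d_3(u^2)=\eta^3$ is nonzero there: the only possible source of a $d_2$ hitting it is a multiple of $\eta qu$, and $d_2(\eta qu)=\eta q\cdot w^2qu=0$. This is a contradiction.
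\end{proof}

Choose a fixed point $m$ of $\tau_{\leq6}\cM$. By Lemma \ref{lem:P}(iii), its image in $\tau_{\leq6}\cB$ lifts to a fixed point of $\cB$. By Galois descent this is an invertible $KO$-linear $\infty$-category $\cD$ with $\Mod_E(\cD)\simeq\Mod_B$. Moreover $\sigma M\simeq M$, because the fixed point comes from $\tau_{\leq6}\cM$. The restriction of scalars of $M$ is a compact generator $N$ of $\cD$, so $\cD$ defines a class $X\in\Br(KO)$.

\begin{prop}\label{prop:invariant}
We have $\psi^5X=X$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:B}(iii), both $\psi^5X-X$ and $2X$ lie in $\Br(KO\mid E)$. By (M2), $2(\psi^5X-X)=(\psi^5-1)(2X)=0$. So $\psi^5X-X$ is either zero or the class detected in $H^6(C_2,\pi_4E)$. It therefore suffices to show that $m$ and $\psi^5m$ have the same image in $\pi_0(\tau_{\leq6}\cB)^{hC_2}$.

We already know that their images in $\pi_0(\tau_{\leq2}\cB)^{hC_2}$ agree. The group $H^2(C_2,\Z_2^\times)$ acts freely on this set, because $\Sigma E$ descends to $KO$. By Lemma \ref{lem:P}(i), $m$ and $\psi^5m$ agree as fixed points of $\tau_{\leq2}\cM$. Since $H^4(C_2,P_2)=0$, they agree as fixed points of $\tau_{\leq4}\cM$. They then differ by a class in $H^6(C_2,P_3)$, whose image in $H^6(C_2,\pi_4E)$ is zero by Lemma \ref{lem:P}(ii).
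\end{proof}

\subsubsection{Descent from $KO$}

\begin{thm}\label{thm:two}
At the prime two, $\Br_1\cong\Z/8\oplus\Z/8\oplus\Z/2$. The last summand maps injectively to $\Br(\bE)$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:invariant}, $\cD$ has a $\psi^5$-semilinear autoequivalence $\gamma$. After composing with $\Sigma$ if necessary, we may assume $\gamma M\simeq M$, by Lemma \ref{lem:B}(ii). This gives an equivalence $\gamma N\simeq N$, and hence a $\psi^5$-semilinear automorphism of the Azumaya $KO$-algebra $A'=\End(N)$. The splitting $E\otimes_{KO}E\simeq E\times E$ gives
\[ \pi_nA'=\pi_n\Hom_B(M,M)\oplus\pi_n\Hom_B(M,\sigma M)=\F_2\oplus\F_2. \]
Both summands are preserved by $\gamma$, since $\psi^5$ commutes with $\sigma$. So $\gamma$ acts trivially on $\pi_*A'$.

Put $A=(A')^{h\Z}$, the fixed points of $\gamma$. Then $KO\otimes A=(KO\otimes A')^{h\Z}$. Here $\pi_n(KO\otimes A')$ is the group of locally constant functions $\Z_2\to\pi_nA'$, on which $\Z$ acts by translation. The invariants are the constant functions and the coinvariants vanish. So $KO\otimes A\simeq A'$. Since $KO$ is descendable, $A$ is an Azumaya algebra over $\Sph$. We have
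\[ E\otimes A\simeq\End(M\oplus\sigma M)\simeq M_2(B), \]
so $[A]$ maps to $4\alpha$, and \eqref{eq:main} is short exact.

It remains to split the sequence. The class $2[A]$ lies in $\Br(\Sph\mid\bKO)$, so there is a Morita equivalence from $A\op$ to $A$ over $\bKO$. Over $\bE$, the free $A$-module is a sum of two copies of $\overline M$. Likewise the free $A\op$-module is a sum of two copies of an indecomposable module $\overline{M'}$. Galois conjugation fixes the free modules, and hence the equivalence classes of $\overline M$ and $\overline{M'}$.

By Lemma \ref{lem:B}(ii), we may shift the Morita equivalence so that it carries $\overline{M'}$ to $\overline M$. All its Galois conjugates then do the same, so they differ from it by even suspensions. By (M3), $2[A]=2Z$ for some $Z\in\Br(\Sph\mid\bKO)$. The class $[A]-Z$ has order two and maps to $4\alpha$.
\end{proof}

\end{document}
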